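\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\bR}{{\mathbb{R}}}
\newcommand{\bE}{{\mathbb{E}}}
\newcommand{\E}{{\mathcal{E}}}
\newcommand{\M}{{\mathcal{M}}}
\newcommand{\N}{{\mathcal{N}}}
\newcommand{\R}{{\mathcal{R}}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ee}{{\mathrm{e}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}

\begin{document}

\title[Euclidean distortion in noncommutative $L_p$-spaces]{Euclidean distortion of finite subsets of noncommutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\it 2020 Mathematics Subject Classification:} 46B85; 46L52.}
\thanks{{\it Key words:} Noncommutative $L_p$-spaces, Mazur maps, Euclidean distortion}

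\begin{abstract}
For $1<p<\infty$, we show that any $n$-point subset of an $L_p$-space, commutative or not, embeds into a Hilbert space with distortion $O_p\big((\log n)^{|\frac 1p-\frac 12|}\big)$. This metric version of Lewis' theorem is optimal. Using the H\"older estimates for the noncommutative Mazur maps, we also get the bound $(\log n)^{\frac 12+o(1)}$ when $p=1$, in particular for the trace class.
\end{abstract}

\maketitle

\section{Introduction}

The Euclidean distortion $c_2(X)$ of a metric space $(X,d)$ is the least $D$ for which some map $F:X\to \ell_2$ satisfies $d(x,y)\leq \|F(x)-F(y)\|\leq D\,d(x,y)$. By a theorem of Lewis \cite{Lew}, it is at most $k^{|\frac 1p-\frac 12|}$ for a $k$-dimensional subspace of $L_p$. The search for metric forms of such results, with the logarithm of the cardinality in place of the dimension, goes back to Johnson and Lindenstrauss \cite{JL}. Here the problem is to decide whether $n$-point subsets of $L_p$ have distortion $O\big((\log n)^{|\frac 1p-\frac 12|}\big)$.

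Bourgain's bound $O(\log n)$ holds for all $n$-point metric spaces \cite{Bou}. For subsets of commutative $L_p$-spaces with $1\leq p\leq 2$, it was improved to $O(\sqrt{\log n}\,\log\log n)$ in \cite{ALN} and then to $O(\sqrt{\log n})$ by Chang, Naor and Ren \cite{CNR}, which settles the commutative case $p=1$. For $p>2$, Naor and Ren \cite{NR} obtained $(\log n)^{\frac 12+o(1)}$ with the help of the Mazur map. We are not aware of an exponent below $\frac 12$ for any $p\neq 2$. The arguments for $p<2$ use that a power of the distance is Hilbertian. This fails for the trace class (see Section 8 in \cite{MN}), for which we know of nothing better than Bourgain's bound. Our purpose is to find the right exponent for every $p$ and every von Neumann algebra. Background on noncommutative $L_p$-spaces can be found in \cite{PX}.

\medskip
\noindent \textbf{Theorem} \textit{Let $\M$ be a von Neumann algebra and let $X\subset L_p(\M)$ have $n\geq 2$ points. If $1<p<\infty$, then
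$$c_2(X)\leq C_p\,(\log n)^{|\frac 1p-\frac 12|}.$$
If $p=1$, then $c_2(X)\leq C_\eta\, (\log n)^{\frac 12+\eta}$ for every $\eta>0$. The constants depend only on $p$ and $\eta$ respectively.}

\medskip

For $1<p<\infty$, this is optimal up to the value of $C_p$, already in $\ell_p$ (Remark \ref{sharp}). For $p=1$ the exponent $\frac 12$ is optimal, but we do not know whether one can take $\eta=0$ as in the commutative case.

The case $p=1$ relies on Ricard's work \cite{Ric} on the Mazur maps $M_{p,q}:v|a|\mapsto v|a|^{\frac pq}$, which compare differences in $L_1(\M)$ with differences in spaces having a better geometry (see \cite{LWZ} for other metric applications). We need Ricard's theorem for $M_{1,q}$ with $q$ close to $1$. In the main estimate, for $p>1$, a square root is applied both to an operator valued field and to a heat kernel, which turns an $L_1$ problem into a bound for an energy.

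In section 2, we treat semifinite algebras for $1<p<\infty$. By duality the problem becomes one about Riesz transforms on a weighted graph, and two further ideas are borrowed there. Splitting a function by an obstacle problem for the square root of the Laplacian is the method of Ouyang, Spector and Stockdale \cite{OSS} for the Euclidean Riesz transform; we give an operator valued form of it. Getting the factor $\log n$ from the entropy of the heat kernel comes from the work of Gurel-Gurevich, Nachmias and Sachdeva \cite{GNS} on electrical flows. What we need of both is proved below. Section 3 deals with $p=1$, and in section 4 we remove the trace by Haagerup's reduction, as in \cite{Ric}.

\section{Semifinite case}

In this section and the next one, $\M$ has a normal faithful semifinite trace $\tau$. The number $c_2(X)$ depends continuously on the points of $X$, and the bounded elements supported by a projection of finite trace are dense in $L_p(\M)$. So we assume that $\tau(1)<\infty$ and $X\subset \M$. We put $\langle a,b\rangle=\tau(ab^*)$ and write $s(a)$ for the support of $|a|$. The constants $C_p$ depend only on $p$ and may change from line to line.

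We begin with two elementary facts, valid for any finite trace. For $a\in L_2$, a projection $e$ and $\lambda>0$,
\begin{equation}\label{cheb}
\tau\big(|a|>\lambda\big)\leq \tau(1-e)+\lambda^{-2}\|ae\|_2^2.
\end{equation}
Indeed, $g=e\wedge 1_{(\lambda,\infty)}(|a|)$ satisfies $\tau(g)\geq \tau(|a|>\lambda)-\tau(1-e)$ and $\lambda^2\tau(g)\leq \|ag\|_2^2\leq \|ae\|_2^2$. Next, let $a^{>\lambda}=a1_{(\lambda,\infty)}(|a|)$, $a^{\leq\lambda}=a-a^{>\lambda}$ and
$$N_\lambda(a)=\lambda^{-1}\big\|a^{>\lambda}\big\|_1+\lambda^{-2}\big\|a^{\leq\lambda}\big\|_2^2.$$
By Fubini's theorem, for $1<p<2$,
\begin{equation}\label{int}
\int_0^\infty \lambda^{p-1}N_\lambda(a)\,d\lambda=\Big(\frac 1{p-1}+\frac 1{2-p}\Big)\|a\|_p^p.
\end{equation}

A \emph{kernel} on a finite set $X$ is a symmetric function $c:X\times X\to\bR_+$ vanishing on the diagonal. Its energy is defined on scalar functions by
$$\E_c(u)=\sum_{x,y}c(x,y)|u(x)-u(y)|^2.$$
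The following duality is classical, see \cite{LLR}.

\begin{lemma}\label{dual}
Let $a,b$ be kernels such that $\sum c'a^2\leq \sum c\,b^2$ for all kernels $c,c'$ with $\E_{c'}\leq \E_c$. Then there is $F:X\to\ell_2$ with $a(x,y)\leq \|F(x)-F(y)\|\leq b(x,y)$ for all $x,y$.
\end{lemma}

\begin{proof}
Taking $c=c'$ gives $a\leq b$. The matrices $(\|F(x)-F(y)\|^2)_{x,y}$ form a closed convex cone. Suppose that it misses the compact convex set of kernels lying between $a^2$ and $b^2$. Then some real symmetric matrix with zero diagonal, seen as a linear form, is nonnegative on the cone and negative on that set. Its entrywise positive and negative parts $c,c'$ contradict the assumption.
\end{proof}

We now fix a set $X$ with $n\geq 2$ points, a kernel $c$, a probability $\nu$ on $X$ with full support and $\varepsilon>0$. Let $\Delta$ be the selfadjoint operator on $L_2(\nu)$ associated with $\E_c$, that is
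$$\Delta u(x)=\frac 2{\nu(x)}\sum_y c(x,y)\big(u(x)-u(y)\big),$$
and put
$$P_t=\ee^{-t\Delta},\qquad L=\Delta+\varepsilon,\qquad R_t=(1+tL)^{-1}.$$
The semigroup $(P_t)$ is Markovian, $R_t$ has nonnegative entries and $R_t1=(1+\varepsilon t)^{-1}$. The only role of $\varepsilon$ is to make $L$ invertible.

Let $m$ be a symmetric probability on the pairs of distinct points of $X$ and $\theta$ a positive function on its support. We say that
$$\partial u(x,y)=\frac{u(x)-u(y)}{\theta(x,y)}$$
is an \emph{admissible gradient} if, for all $x\in X$ and all scalar functions $u$,
\begin{equation}\label{adm}
\sum_y m(x,y)\leq 3\nu(x)\qquad\textrm{and}\qquad \|\partial u\|_{L_2(m)}^2\leq \E_c(u).
\end{equation}
Its adjoint is $\partial^*:L_2(m)\to L_2(\nu)$.

All these operators are scalar matrices, so they act on operator valued functions. We identify $L_p(\nu;L_p(\M))$ with $L_p(\N)$, where $\N=\ell_\infty(X)\otimes\M$ has the trace $\tau_\nu=\nu\otimes\tau$. For functions of pairs, we use $\tau_m=m\otimes\tau$ in the same way. By \eqref{adm}, $\partial L^{-1/2}$ is a contraction between the corresponding $L_2$-spaces.

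From the formula
\begin{equation}\label{sqrt}
\sqrt s=\frac 1{2\sqrt\pi}\int_0^\infty (1-\ee^{-ts})\,\frac{dt}{t^{3/2}},
\end{equation}
the off-diagonal entries of $L^{1/2}$ are nonpositive. Moreover $L^{1/2}1=\sqrt\varepsilon$. Thus, for $A=L$ as well as for $A=L^{1/2}$, there are a kernel $c_A$ and a number $\varepsilon_A>0$ with
\begin{equation}\label{form}
\langle Au,v\rangle=\sum_{x,y}c_A(x,y)\big\langle u(x)-u(y),v(x)-v(y)\big\rangle+\varepsilon_A\langle u,v\rangle,\qquad u,v\in L_2(\N).
\end{equation}

The first part of the next lemma replaces the Calder\'on-Zygmund decomposition. The second one is a form of Yeadon's maximal inequality \cite{Yea}.

\begin{lemma}\label{obs}
Let $\lambda>0$.
\begin{enumerate}[i)]
\item Any $\psi\in L_2(\N)$ can be written as $\psi=\mu+L^{1/2}u$ with $\mu,u\in L_2(\N)$ and
$$\|\mu\|_2^2\leq 2\lambda^2N_\lambda(\psi),\qquad \tau_\nu\big(s(u)\big)\leq 2N_\lambda(\psi).$$
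\item For any $a\in \N^+$, there is a projection $e\in\N$ such that $\tau_\nu(1-e)\leq \|a\|_1/\lambda$ and $e(R_t^2a)e\leq 2\lambda$ for all $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be $L$ or $L^{1/2}$ and let $K\subset L_2(\M)$ be a closed convex set containing $0$. Given $\psi$, let $\mu$ be the $K$-valued function which is closest to $\psi$ for the equivalent Hilbertian norm $\|A^{-1/2}\cdot\|_2$. Put $u=A^{-1}(\psi-\mu)$. By varying $\mu$ at a single point, we get
\begin{equation}\label{var}
\re\big\langle u(x),\mu(x)-k\big\rangle\geq 0\qquad\textrm{for all }x\in X,\ k\in K.
\end{equation}

For {\it i)}, take $A=L^{1/2}$ and $K=\{k\in\M\;|\;\|k\|_\infty\leq\lambda\}$. Using \eqref{var} with $k=\mu(y)$ and $k=0$ in \eqref{form} gives $\re\langle Au,\mu\rangle\geq 0$. Hence
$$\|\mu\|_2^2\leq \re\langle\psi,\mu\rangle\leq \lambda\big\|\psi^{>\lambda}\big\|_1+\frac 12\big\|\psi^{\leq\lambda}\big\|_2^2+\frac 12\|\mu\|_2^2,$$
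which yields the first inequality. Let $u=v|u|$ be the polar decomposition. The choice $k=\lambda v(x)$ gives $\re\langle u,\mu\rangle\geq\lambda\|u\|_1$, so that
$$\big\|(\mu-\lambda v)|u|^{\frac 12}\big\|_2^2\leq 2\lambda^2\|u\|_1-2\lambda\re\langle u,\mu\rangle\leq 0.$$
Thus $\mu\,s(u)=\lambda v$ and $\lambda^2\tau_\nu(s(u))\leq\|\mu\|_2^2$.

For {\it ii)}, we work in the selfadjoint part with $A=L$, $\psi=a$ and $K=\{k=k^*\;|\;k\leq\lambda\}$. Taking $k\leq\mu(x)$ in \eqref{var} shows that $u\geq 0$. Taking $k=\lambda$ then shows that $s(\lambda-\mu)s=0$, where $s=s(u)$. As $\langle u(x),s(x)-s(y)\rangle=\tau\big(u(x)(1-s(y))\big)\geq0$, formula \eqref{form} gives $\langle Lu,s\rangle\geq 0$. Therefore
$$\lambda\tau_\nu(s)=\langle\mu,s\rangle\leq\langle a,s\rangle\leq\|a\|_1.$$
Moreover $R_ta=R_t\mu+(u-R_tu)/t\leq\lambda+u/t$, so $e=1-s$ satisfies $e(R_ta)e\leq\lambda$ for all $t>0$. Finally $R_t^2a\leq 2R_{2t}a$, because $r\ee^{-r}\leq \ee^{-r/2}$ and
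\begin{equation}\label{res}
R_t^2=\int_0^\infty r\ee^{-r}\ee^{-rtL}\,dr,\qquad 2R_{2t}=\int_0^\infty \ee^{-r/2}\ee^{-rtL}\,dr.
\end{equation}
\end{proof}

\begin{cor}\label{riesz}
If $1<p<2$ and $\partial$ is admissible, then for any $\psi\in L_p(\N)$,
$$\big\|\partial L^{-1/2}\psi\big\|_p\leq C_p\|\psi\|_p.$$
\end{cor}

\begin{proof}
We may assume $\psi\in L_2(\N)$. For $\lambda>0$, Lemma \ref{obs} gives $\partial L^{-1/2}\psi=\partial L^{-1/2}\mu+\partial u$. The projection $e(x,y)=1-s(u(x))\vee s(u(y))$ satisfies $(\partial u)e=0$, and $\tau_m(1-e)\leq 6\tau_\nu(s(u))$ by \eqref{adm}. By \eqref{cheb},
$$\tau_m\big(|\partial L^{-1/2}\psi|>\lambda\big)\leq 6\tau_\nu\big(s(u)\big)+\lambda^{-2}\|\mu\|_2^2\leq 14N_\lambda(\psi).$$
We integrate against $p\lambda^{p-1}d\lambda$ and use \eqref{int}.
\end{proof}

We turn to the adjoint $L^{-1/2}\partial^*$, for the same range of $p$. This is where the cardinality of $X$ matters. For $z\in X$, let $\rho_{t,z}=R_t^2\big(1_{\{z\}}/\nu(z)\big)\geq 0$, so that $R_t^2u(z)=\sum_x\nu(x)\rho_{t,z}(x)u(x)$. For a pair $\gamma$ in the support of $m$, put
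$$w(\gamma)=\sum_z\nu(z)\int_0^\infty\big|\partial\sqrt{\rho_{t,z}}\,(\gamma)\big|^2\,dt.$$

\begin{lemma}\label{ent}
If $\partial$ is admissible, then $\sum_\gamma m(\gamma)w(\gamma)\leq\frac 14\log n$.
\end{lemma}

\begin{proof}
Fix $z$ and let $p_t=P_t\big(1_{\{z\}}/\nu(z)\big)$. For $t>0$, this probability density is positive on the connected component of $z$ in the graph $\{c>0\}$ and vanishes elsewhere. Its entropy $H(t)=\sum_x\nu(x)p_t(x)\log p_t(x)$ is nonnegative and $H(0)=-\log\nu(z)$. Since $(\alpha-\beta)(\log\alpha-\log\beta)\geq 4(\sqrt\alpha-\sqrt\beta)^2$, we have $-H'(t)\geq 4\E_c(\sqrt{p_t})$.

The functional $u\mapsto\E_c(\sqrt u)$ is convex and positively homogeneous on nonnegative functions. So by \eqref{res},
$$\int_0^\infty\E_c(\sqrt{\rho_{t,z}})\,dt\leq\int_0^\infty\!\!\int_0^\infty r\ee^{-r}\E_c(\sqrt{p_{rt}})\,dr\,dt=\int_0^\infty\E_c(\sqrt{p_t})\,dt\leq-\frac 14\log\nu(z).$$
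We conclude with \eqref{adm} and $-\sum_z\nu(z)\log\nu(z)\leq\log n$.
\end{proof}

We also need a standard square function estimate.

\begin{lemma}\label{lp}
If $2<q<\infty$, $\psi\in\N$ and $\psi_t=L^{1/2}R_t\psi$, then
$$\Big\|\Big(\int_0^\infty\psi_t\psi_t^*\,dt\Big)^{\frac 12}\Big\|_q\leq C_q\|\psi\|_q.$$
\end{lemma}

\begin{proof}
We use the following theorem from \cite{HP} (see also Theorem 10.7.12 in \cite{HNVW}). If $-L$ generates a semigroup of positive contractions on $L_q(\nu)$ and $Y$ is a UMD space, then $L$ has a bounded $H^\infty$-calculus on $L_q(\nu;Y)$ for the sector $|\arg\zeta|<\frac{3\pi}4$, with a bound depending only on $q$ and the UMD constant of $Y$. For $Y=L_q(\M)$, the latter is controlled by $q$, see \cite{PX}.

Let $G(\zeta)=\zeta^{1/2}/(1+\zeta)$. The finite sums $\sum_j\pm G(2^jt\zeta)$, $t>0$, are uniformly bounded on that sector. Thus the elements $b_j=G(2^jtL)\psi$ satisfy, for independent random signs $\epsilon_j$,
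$$\Big\|\sum_j b_jb_j^*\Big\|_{\frac q2}\leq\bE\Big\|\sum_j\epsilon_jb_j\Big\|_q^2\leq C_q\|\psi\|_q^2.$$
As $\psi_t=t^{-1/2}G(tL)\psi$, it remains to integrate over $t\in[1,2]$ against $dt/t$.
\end{proof}

Here is the main estimate.

\begin{lemma}\label{main}
Let $1<p<2$ and let $\partial$ be admissible. If $\omega$ is an $\M$-valued function on the support of $m$ with $\|\omega(\gamma)\|_p\leq 1$ for all $\gamma$, then
$$\big\|L^{-1/2}\partial^*\omega\big\|_p\leq C_p(\log n)^{\frac 1p-\frac 12}.$$
\end{lemma}

\begin{proof}
Put $h=\log n$, $\phi_t=R_t^2\partial^*\omega$ and $S=\big(\int_0^\infty\phi_t\phi_t^*\,dt\big)^{1/2}\in\N$. We have $L^{-1/2}=2\int_0^\infty L^{1/2}R_t^3\,dt$. With the notation of Lemma \ref{lp} and $\frac 1p+\frac 1q=1$, the H\"older inequality for rows gives
$$\big|\big\langle L^{-1/2}\partial^*\omega,\psi\big\rangle\big|=2\Big|\int_0^\infty\tau_\nu(\phi_t\psi_t^*)\,dt\Big|\leq C_p\|S\|_p\|\psi\|_q.$$
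So it is enough to prove that $\|S\|_p^p\leq C_ph^{1-\frac p2}$.

Fix $\lambda>0$ and let $\alpha=\lambda/\sqrt h$ and $\beta=\lambda\sqrt h$. We split $\omega$ into $\omega'=\omega^{>\beta}$ and $\omega''=\omega^{\leq\beta}$, and $\phi_t=\phi_t'+\phi_t''$ accordingly. By the spectral theorem,
\begin{equation}\label{small}
\int_0^\infty\|\phi_t''\|_2^2\,dt=\frac 13\big\|L^{-1/2}\partial^*\omega''\big\|_2^2\leq\|\omega''\|_2^2.
\end{equation}

To deal with $\omega'$, consider the positive element of $\N$ given by
$$a(x)=\frac 1{\nu(x)}\sum_ym(x,y)\big(|\omega'(x,y)^*|+|\omega'(y,x)^*|\big).$$
It has $\|a\|_1=2\|\omega'\|_1$. Lemma \ref{obs} provides a projection $e\in \N$ with $\tau_\nu(1-e)\leq 2\|\omega'\|_1/\alpha$ and $e(R_t^2a)e\leq 2\alpha$ for all $t$. In the formula
$$\phi_t'(z)=\sum_\gamma m(\gamma)\,\partial\rho_{t,z}(\gamma)\,\omega'(\gamma),$$
we factorize both $\rho_{t,z}$ and $\omega'$ through the Mazur map $M_{1,2}$. For $\gamma=(x,y)$, this gives $\partial\rho_{t,z}(\gamma)\,\omega'(\gamma)=A_\gamma B_\gamma$ with
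$$A_\gamma=\Big(\sqrt{\rho_{t,z}(x)}+\sqrt{\rho_{t,z}(y)}\Big)\,|\omega'(\gamma)^*|^{\frac 12},\qquad B_\gamma=\partial\sqrt{\rho_{t,z}}\,(\gamma)\;M_{1,2}\big(\omega'(\gamma)\big).$$
Note that $\sum_\gamma m(\gamma)A_\gamma A_\gamma^*\leq 2R_t^2a(z)$. By the Cauchy-Schwarz inequality,
\begin{align*}
\big\|e(z)\phi_t'(z)\big\|_2^2&\leq\Big\|\sum_\gamma m(\gamma)\,e(z)A_\gamma A_\gamma^*e(z)\Big\|_\infty\,\sum_\gamma m(\gamma)\|B_\gamma\|_2^2\\
&\leq 4\alpha\sum_\gamma m(\gamma)\big|\partial\sqrt{\rho_{t,z}}\,(\gamma)\big|^2\,\|\omega'(\gamma)\|_1.
\end{align*}
Integrating in $z$ and $t$, we obtain
\begin{equation}\label{large}
\int_0^\infty\|e\phi_t'\|_2^2\,dt\leq 4\alpha\sum_\gamma m(\gamma)w(\gamma)\|\omega'(\gamma)\|_1.
\end{equation}

We have $\|Se\|_2^2=\int_0^\infty\|e\phi_t\|_2^2\,dt$. Putting together \eqref{cheb}, \eqref{small} and \eqref{large},
\begin{align*}
\tau_\nu(S>\lambda)&\leq\frac 2\alpha\|\omega'\|_1+\frac{8\alpha}{\lambda^2}\sum_\gamma m(\gamma)w(\gamma)\|\omega'(\gamma)\|_1+\frac 2{\lambda^2}\|\omega''\|_2^2\\
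&\leq 8\sum_\gamma m(\gamma)\big(h+w(\gamma)\big)N_{\beta}\big(\omega(\gamma)\big),
\end{align*}
since $1/\alpha=h/\beta$, $\alpha/\lambda^2=1/\beta$ and $1/\lambda^2=h/\beta^2$. We integrate against $p\lambda^{p-1}d\lambda=ph^{-\frac p2}\beta^{p-1}d\beta$. By \eqref{int} and Lemma \ref{ent},
$$\|S\|_p^p\leq C_ph^{-\frac p2}\sum_\gamma m(\gamma)\big(h+w(\gamma)\big)\|\omega(\gamma)\|_p^p\leq C_ph^{1-\frac p2}.$$
\end{proof}

We can now prove the theorem for $1<p<\infty$, $p\neq 2$, the case $p=2$ being trivial. Let $f:X\to\M$ be the inclusion and $d(x,y)=\|x-y\|_p$. Consider kernels with $\E_{c'}\leq\E_c$. We may assume that $c'\neq 0$, hence $c\neq0$, and normalize them so that
$$\sum c\,d^2=1,\qquad\sum c'd^2=D^2.$$
By Lemma \ref{dual}, we have to show that $D\leq C_p(\log n)^{|\frac 1p-\frac 12|}$.

Let $\partial$ be the gradient given by $m=c\,d^2$ and $\theta=d$, and $\partial'$ the one given by $m'=c'd^2/D^2$ and $\theta'=d/D$. We choose for $\nu$ the average of the marginal of $m$, the marginal of $m'$ and the uniform probability. Since $\|\partial u\|_2^2=\E_c(u)$ and $\|\partial'u\|_2^2=\E_{c'}(u)$, both gradients are admissible and $\Delta=\partial^*\partial$. By construction,
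$$\|\partial f(\gamma)\|_p=1\qquad\textrm{and}\qquad\|\partial'f(\gamma)\|_p=D$$
on the supports of $m$ and $m'$ respectively. The scalar matrix $\varepsilon\partial'L^{-1}$ has norm at most $\sqrt\varepsilon$ on $L_2$, so that
\begin{equation}\label{fact}
\partial'f=\lim_{\varepsilon\to 0}\partial'L^{-1}\Delta f=\lim_{\varepsilon\to 0}\big(\partial'L^{-1/2}\big)\big(L^{-1/2}\partial^*\big)\,\partial f.
\end{equation}

If $p<2$, we apply Lemma \ref{main} to $\partial$ and $\omega=\partial f$, then Corollary \ref{riesz} to $\partial'$. This gives $D=\|\partial'f\|_p\leq C_p(\log n)^{\frac 1p-\frac 12}$.

If $p>2$, the two gradients exchange their roles. Let $p'$ be the conjugate exponent and $\omega(\gamma)=M_{p,p'}\big(\partial'f(\gamma)/D\big)$, so that $\|\omega(\gamma)\|_{p'}=1$ and $\langle\partial'f,\omega\rangle=D$. By \eqref{fact},
$$D\leq\limsup_{\varepsilon\to0}\big\|L^{-1/2}\partial^*\partial f\big\|_p\,\big\|L^{-1/2}(\partial')^*\omega\big\|_{p'}.$$
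The first factor is at most $C_p$, by duality from Corollary \ref{riesz} in $L_{p'}$. By Lemma \ref{main}, the second one is at most $C_p(\log n)^{\frac 1{p'}-\frac 12}$. As $\frac 1{p'}-\frac 12=\frac 12-\frac 1p$, the proof is complete.

\begin{rk}\label{sharp}{\rm
The matching lower bounds in $\ell_p$ are well known. For $1\leq p\leq 2$, the cube $\{0,1\}^k$ has distortion $k^{\frac 1p-\frac 12}$ by \cite{Enf}.

For $p>2$, one can use thin versions of the diamonds of \cite{NewR}. Let $\delta=k^{-1/p}$ and start from a segment. Replace each edge $[x,y]$ by the quadrilateral with the two new vertices $\frac 12(x+y\pm\delta\|x-y\|_p\,\xi)$, where $\xi$ is a basis vector not used before. After $k$ rounds, there are at most $4^k$ points. If a noncontracting map into $\ell_2$ stretches an edge by $\Lambda$, then by the parallelogram inequality it stretches one of its four successors by at least $(\Lambda^2+\delta^2)^{1/2}(1+\delta^p)^{-1/p}$. Hence the distortion is at least $\ee^{-\frac 1p}k^{\frac 12-\frac 1p}$.}
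\end{rk}

\section{The case $p=1$}

The constants above blow up when $p\to1$. We will instead work at one scale at a time, move to $L_p$ by a Mazur map, and put the scales together with Theorem 4.1 in \cite{ALN}:

\begin{thm}\label{glue}
Let $(X,d)$ be a metric space with $n\geq3$ points, $C>0$ and $\frac 12\leq\kappa\leq1$. Assume that for all $r>0$ and $S\subset X$ with $|S|\geq2$, there is a $1$-Lipschitz map $F:X\to\ell_2$ such that
$$\|F(x)-F(y)\|\geq\frac r{C(\log|S|)^\kappa}\qquad\textrm{for }x,y\in S\textrm{ with }r\leq d(x,y)\leq 6r.$$
Then $c_2(X)\leq C'(\log n)^\kappa\log\log n$, where $C'$ depends only on $C$ and $\kappa$.
\end{thm}

As $M_{1,p}$ is only H\"older, it has to be smoothed. For this we use that $\ell_q$, $q\geq2$, has Markov type 2 \cite{NPSS}: for any stationary reversible Markov chain $(Z_j)$ on a finite set and any map $J$ from this set to $\ell_q$,
\begin{equation}\label{mt}
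\bE\|J(Z_N)-J(Z_0)\|_q^2\leq 16(q-1)N\,\bE\|J(Z_1)-J(Z_0)\|_q^2.
\end{equation}
The link between Markov type and embeddings at a single scale appears in \cite{DLP} for subsets of commutative $L_1$.

\begin{lemma}\label{hol}
Let $(X,d)$ be a finite metric space, $S\subset X$ with $|S|=k\geq2$, and $1<p<2$. Assume that $f:S\to\M$ satisfies $\|f(x)-f(y)\|_p^p\leq d(x,y)$. Then for any $r>0$, there is a $1$-Lipschitz map $F:X\to\ell_2$ such that
$$\|F(x)-F(y)\|\geq\frac r{C_p\sqrt{\log k}}\qquad\textrm{for }x,y\in S\textrm{ with }\|f(x)-f(y)\|_p^p\geq r.$$
\end{lemma}

\begin{proof}
After rescaling, $r=1$. Let $c,c'$ be kernels on $X$ with $\E_{c'}\leq\E_c$, where $c'$ has total mass $1$ and is supported by the pairs in the statement. Put $B=\sum c\,d^2>0$. By Lemma \ref{dual}, it suffices to prove that $B\log k\geq1/C_p$.

Extend $f$ by $0$ outside $S$. Let $\nu_0$ be the marginal of $c'$, $\nu_1$ the uniform probability on $X$ and $\nu=(1-\delta)\nu_0+\delta\nu_1$, with $0<\delta\leq\frac 12$. The gradient $\partial$ given by $m=c'$ and $\theta=1$ is admissible, and $\|\partial f\|_p\geq1$.

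Let $(Z_t)$ be the stationary chain with semigroup $(P_t)$. For $x\neq y$, the probability that $(Z_0,Z_t)=(x,y)$ is $2c(x,y)t+O(t^2)$. Take $q=2+\log k$ and $J(x)=(d(x,s))_{s\in S}\in\ell_q^k$. This map is $\ee$-Lipschitz on $X$ and does not contract distances in $S$. We apply \eqref{mt} to $(Z_{jt/N})_j$ and let $N\to\infty$ to get
$$\bE\|J(Z_t)-J(Z_0)\|_q^2\leq bt,\qquad\textrm{where }b=32\ee^2(q-1)B.$$
Since $\nu(X\setminus S)\leq\delta$, it follows that
$$\|f-P_tf\|_p^p\leq\bE\|f(Z_0)-f(Z_t)\|_p^p\leq\sqrt{bt}+2\delta\max_{x,y}\|f(x)-f(y)\|_p^p.$$
Put $T=16^{-2p}/b$ and choose $\delta$ so that the last term is at most $16^{-p}$. Then for all $t>0$,
$$\|f-P_tf\|_p\leq\frac 18\max\Big\{1,\frac tT\Big\}^{\frac 1{2p}}.$$

Let $g=\frac 1T\int_0^TP_tf\,dt$. We have $\|f-g\|_p\leq\frac 18$ and $\nu_0\leq2\nu$, hence $\|\partial g\|_p\geq1-4\|f-g\|_p\geq\frac 12$. On the other hand $\Delta g=(f-P_Tf)/T$, so that $\|g-P_tg\|_p\leq t/T$. We also have $\|g-P_tg\|_p\leq\|f-P_tf\|_p$. By \eqref{sqrt},
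$$\big\|\Delta^{1/2}g\big\|_p\leq\int_0^T\frac tT\,\frac{dt}{t^{3/2}}+\int_T^\infty\Big(\frac tT\Big)^{\frac 1{2p}}\frac{dt}{t^{3/2}}\leq\frac{C_p}{\sqrt T},$$
as $p>1$. Letting $\varepsilon\to0$ in Corollary \ref{riesz} gives $\|\partial g\|_p\leq C_p\|\Delta^{1/2}g\|_p$. Therefore $T\leq C_p$, which is the required bound on $B$.
\end{proof}

We come back to $X\subset L_1(\M)$ and fix $1<p\leq\frac 32$. The main theorem of \cite{Ric} says that $M_{1,p}$ is $\frac 1p$-H\"older and that $M_{p,1}$ is Lipschitz on unit balls, with constants depending only on $p$. By homogeneity, if $\|a\|_1,\|b\|_1\leq R$, then
\begin{equation}\label{maz}
C_p^{-1}R^{1-p}\|a-b\|_1^p\leq\big\|M_{1,p}(a)-M_{1,p}(b)\big\|_p^p\leq C_p\|a-b\|_1.
\end{equation}

Let $r>0$ and $S\subset X$ with $|S|=k\geq2$. Put $R=r(6+\log2k)$, and $S_s=\{x\in S\;|\;d(x,s)\leq R\}$ for $s\in S$. Thanks to \eqref{maz}, Lemma \ref{hol} applies to a multiple of $x\mapsto M_{1,p}(x-s)$ on $S_s$, with $r(r/R)^{p-1}/C_p$ in place of $r$. It gives a $1$-Lipschitz map $F_s:X\to\ell_2$ such that
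$$\|F_s(x)-F_s(y)\|\geq\sigma=\frac r{C_p(\log k)^{p-\frac 12}}\qquad\textrm{for }x,y\in S_s\textrm{ with }d(x,y)\geq r.$$
If $S_s$ is a single point we take $F_s=0$. We may assume $\sigma\leq r$. As the Gaussian kernel is positive definite, there are maps $G_s:X\to\ell_2$ with
$$\big\langle G_s(x),G_s(y)\big\rangle=\sigma^2\exp\big(-\|F_s(x)-F_s(y)\|^2/(2\sigma^2)\big).$$
They are $1$-Lipschitz, have constant norm $\sigma$, and separate the same pairs by at least $\sigma/2$.

We patch them together by setting
$$a_s(x)=\frac{\ee^{-d(x,s)/r}}{\sum_{s'\in S}\ee^{-d(x,s')/r}},\qquad F(x)=\Big(\sqrt{a_s(x)}\,G_s(x)\Big)_{s\in S}.$$
Then
$$\|F(x)-F(y)\|^2=\sigma^2\sum_s\Big(\sqrt{a_s(x)}-\sqrt{a_s(y)}\Big)^2+\sum_s\sqrt{a_s(x)a_s(y)}\,\|G_s(x)-G_s(y)\|^2.$$
Since $\log a_s$ is $\frac 2r$-Lipschitz and $\sum_sa_s=1$, the first term is at most $2d(x,y)^2$ and the second one at most $d(x,y)^2$. So $F$ is $\sqrt3$-Lipschitz.

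Now let $x,y\in S$ with $r\leq d(x,y)\leq6r$. The denominator of $a_s(x)$ is at least $1$, so the points $s$ with $d(x,s)\leq r\log2k$ carry at least half of $\sum_sa_s(x)$. For each of them, $x,y\in S_s$ and $a_s(y)\geq\ee^{-12}a_s(x)$. Hence $\|F(x)-F(y)\|^2\geq\ee^{-6}\sigma^2/8$.

Thus Theorem \ref{glue} applies with $\kappa=p-\frac 12$, and for $n\geq3$,
$$c_2(X)\leq C_p(\log n)^{p-\frac 12}\log\log n.$$
Choosing $p<1+\eta$ proves the theorem for $L_1(\M)$.

\section{General case}

For an arbitrary von Neumann algebra, $L_p(\M)$ is understood in the sense of Haagerup. We use the following consequence of the reduction theorem of \cite{HJX} (see section 3 of \cite{Ric} for this form, which covers weights).

\begin{thm}
Let $\M$ be a von Neumann algebra and $1\leq p<\infty$. There are a von Neumann algebra $\R$ such that $L_p(\R)$ contains $L_p(\M)$ isometrically, and contractive projections $E_j$ on $L_p(\R)$ such that
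\begin{enumerate}[i)]
\item the range of each $E_j$ is isometric to the $L_p$-space of a semifinite von Neumann algebra,
\item $\|E_j(x)-x\|_p\to0$ for all $x\in L_p(\R)$.
\end{enumerate}
\end{thm}

Let $X\subset L_p(\M)$ have $n$ points. For $j$ large, $E_j$ is injective on $X$, and the ratios $\|E_j(x)-E_j(y)\|_p/\|x-y\|_p$ tend to $1$ for $x\neq y$. Hence $c_2(X)=\lim_jc_2(E_j(X))$. The estimates of sections 2 and 3 apply to $E_j(X)$, with constants that do not depend on the algebra. This proves the theorem.

\end{document}
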